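# Topological K-theory of singular stacks and PI algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Blanc identified his topological K-theory of dg categories, and its Chern character, on separated schemes of finite type. We extend the identification of K-theory to singular quotient stacks. We prove that the complexified Chern character is an equivalence for coherent complexes on every algebraic stack of finite type, and for perfect complexes on every quasi-projective quotient stack. This proves both statements expected by Halpern-Leistner and Pomerleano. Both hold with noncommutative coefficients, and the second covers all finitely generated PI algebras. We also show that neither smoothness nor properness can be omitted from Blanc's lattice conjecture.

## 1. Introduction

Blanc [Bl, Theorem 1.1] constructed a localizing invariant $K^{\rm top}$ of dg categories over $\mathbb C$ and a Chern character $K^{\rm top}\to HP$. For a separated scheme $X$ of finite type he proved that $K^{\rm top}(\operatorname{Perf}X)\simeq KU(X(\mathbb C))$, compatibly with the classical Chern character. Hence $\mathcal C=\operatorname{Perf}X$ has the **lattice property**:
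$$K^{\rm top}(\mathcal C)\otimes\mathbb C\xrightarrow{\ \sim\ }HP(\mathcal C).$$
His lattice conjecture asserts this property for all smooth and proper $\mathcal C$.

### Previous results

- Halpern-Leistner and Pomerleano [HLP] identified $K^{\rm top}(\operatorname{Perf}[X/G])$ with equivariant topological K-theory for *smooth* $G$-quasi-projective $X$. They proved the lattice property for smooth Deligne–Mumford stacks and for smooth quotient stacks with a semi-complete KN stratification. In their introduction they state the expectation that it holds for $D^b(\mathcal X)$ for any finite type stack and for $\operatorname{Perf}[X/G]$ for any quotient stack.
- Konovalov [Ko] proved it for connective dg algebras that are proper, or whose $H_0$ is a nilpotent extension of a finitely generated commutative algebra. He also treated certain group algebras. Elmanto and Sosnilo [ES] treated derived enhancements of certain smooth stacks.
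- Khan [Kh] proved it for perfect complexes on singular stacks with separated diagonal and *nice* stabilizers, meaning that their identity components are tori. He also proved it for coherent complexes on algebraic spaces, extending Brown and Walker [BW].

Related work on stacks includes [To] and [KS].

### New results

**Theorem A.** *Let $\mathcal C$ be a dg category with a bounded t-structure. Suppose its heart has a $\mathbb C$-linear exact faithful functor to the finitely generated modules over some finitely generated commutative $\mathbb C$-algebra. Then $\mathcal C$ has the lattice property.*

*In particular, $D^b_{\rm coh}(\mathcal X,\mathcal A)$ has the lattice property for every derived algebraic stack $\mathcal X$ of finite type and every connective quasi-coherent algebra $\mathcal A$ with $H_0\mathcal A$ coherent.*

There is no condition on the stabilizers, which need not even be affine.

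A *PI algebra* is an algebra satisfying a polynomial identity. Call a connective quasi-coherent associative algebra $\mathcal A$ on $\mathcal X$ *of PI type* if $H_0\Gamma(U,\mathcal A)$ is a finitely generated PI algebra for every smooth map $U\to\mathcal X$ with $U$ affine. This holds whenever $H_0\mathcal A$ is coherent. Write $\operatorname{Perf}(\mathcal X,\mathcal A)$ for the compact $\mathcal A$-modules in $D_{\rm qc}(\mathcal X)$.

**Theorem B.** *Let any linear algebraic group $G$ act on a quasi-separated derived algebraic space $X$ of finite type. Put $\mathcal X=[X/G]$, and assume that $D_{\rm qc}(\mathcal X)$ is compactly generated. Then $\operatorname{Perf}(\mathcal X,\mathcal A)$ has the lattice property for every $\mathcal A$ of PI type.*

Compact generation is automatic if $X$ is $G$-quasi-projective [BFN], which is the meaning of "quotient stack" in [HLP]. So Theorems A and B with $\mathcal A=\mathcal O$ prove both expectations of [HLP]. When $\mathcal X$ is a point, Theorem B covers every finitely generated PI algebra, noetherian or not.

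**Theorem C.** *Let $G$ be reductive, with maximal compact subgroup $G_c$. For all $G$-quasi-projective schemes $X$, with arbitrary singularities, there is a natural equivalence*
$$K^{\rm top}(\operatorname{Perf}[X/G])\simeq KU_{G_c}(X(\mathbb C))$$
*with representable equivariant K-theory.*

**Proposition D.** *The lattice property fails for some finitely presented algebra, for some smooth connective dg algebra, and for some proper dg algebra.*

So neither "PI" nor "connective" can be omitted from Theorem B. Theorems A and B prove Blanc's conjecture for every smooth and proper semiorthogonal component of the categories they cover. We do not settle the conjecture in general.

The proofs have three ingredients:

- a dévissage theorem for $HP$ (§3);
- invariance under affine line bundles for every $\mathbb A^1$-invariant localizing invariant, with arbitrary dg categories as coefficients (§4);
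- a birational argument for graded orders (§5).

## 2. Conventions and known facts

A dg category means a small idempotent-complete $\mathbb C$-linear stable $\infty$-category. Degrees are homological. A localizing invariant sends exact sequences to fibre sequences of spectra, and need not preserve filtered colimits. For a dg algebra $A$ we write $E(A)=E(\operatorname{Perf}A)$. Put
$$F=\operatorname{fib}(K^{\rm top}\otimes\mathbb C\to HP).$$
This is a localizing invariant with rational homotopy groups. The lattice property says that $F(\mathcal C)=0$.

**(K1)** $K^{\rm top}(\mathcal C)$ is obtained from the topological realization of the presheaf $S\mapsto K(\mathcal C\otimes S)$ by inverting the Bott element. Realization preserves colimits, inverts $\mathbb A^1$-equivalences, and depends only on the values at smooth commutative algebras $S$ [Bl, §3]. In particular, $K^{\rm top}$ preserves filtered colimits.

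**(K2)** $K^{\rm top}$, $HP$ and $F$ are $\mathbb A^1$-invariant: they invert $\mathcal C\to\mathcal C[t]$ for every $\mathcal C$. For $K^{\rm top}$ this follows from (K1). For $HP$, the mixed complex of $\mathbb C[t]$ is the sum of $\mathbb C$ and a free mixed complex. Any tensor product with a free mixed complex is free, and so has zero periodic homology.

**(K3)** $K^{\rm top}$, $HP$ and $F$ invert every map of connective dg algebras that is surjective on $H_0$ with nilpotent kernel [Ko, Theorem 1.2], [Go].

**(K4)** Suppose a map of ordinary algebras $A\to A'$ carries an ideal $J$ isomorphically onto an ideal of $A'$. Then $F$ sends the square formed by $A,A',A/J,A'/J$ to a cartesian square. For $HP$ this is [CQ]. For $K^{\rm top}$, (K1) lets us replace $K$ by homotopy K-theory, which has this property [We].

## 3. Dévissage and the proof of Theorem A

Let $\mathcal L_d$ be the class of dg categories with $F=0$ and $HH_i=0$ for all $i>d$. The following continuity argument is standard; compare [BP].

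**Lemma 3.1.** *Periodic homology commutes with filtered colimits of mixed complexes whose homology lies in degrees $\le d$. The class $\mathcal L_d$ is closed under filtered colimits and extensions.*

*Proof.* For such mixed complexes $HC^-_n=0$ when $n>d$. Hence $HP_n\cong HC_{n-2}$ for $n\ge d+2$. Now use that $HC$ preserves filtered colimits and that $HP$ is 2-periodic. The claim about $\mathcal L_d$ follows from this, (K1), and the long exact sequences of $F$ and $HH$. ∎

Call a division algebra *$d$-bounded* if it is finite over its centre and the centre is a finitely generated field of transcendence degree $\le d$ over $\mathbb C$.

**Lemma 3.2.** *Let $\Lambda$ be a finite product of $d$-bounded division algebras. Then $\Lambda$ has flat dimension $\le d$ over $\Lambda\otimes\Lambda^{\rm op}$, and $\operatorname{Perf}\Lambda\in\mathcal L_d$.*

*Proof.* It suffices to treat one division algebra $D$, with centre $Z$. The field $Z$ is the function field of a smooth variety of dimension $\le d$. So it has flat dimension $\le d$ over $Z\otimes Z$. By Blanc's theorem and Lemma 3.1, applied to the affine open subsets of this variety, $F(Z)=0$.

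Since $D\otimes_ZD^{\rm op}\cong\operatorname{End}_Z(D)$, there is an isomorphism of bimodules
$$D\otimes_ZD\cong D^{\oplus[D:Z]}.\tag{1}$$
The left side is the flat base change of $Z$ from $Z\otimes Z$ to $D\otimes D^{\rm op}$. This gives the bound on flat dimension. By (1), restriction followed by induction, $F(D)\to F(Z)\to F(D)$, is multiplication by $[D:Z]$. Hence $F(D)=0$. (This transfer argument is as in [TV].) ∎

**Proposition 3.3.** *Let $B$ be a dg algebra with $H_iB=0$ for $i>0$ and with $H_0B=\Lambda$ as in Lemma 3.2. Then $\Lambda\to B$ induces equivalences on $K^{\rm top}$ and $HP$, and $\operatorname{Perf}B\in\mathcal L_d$.*

*Proof.* Let $A\subset B$ be the connective cover, a dg subalgebra quasi-isomorphic to $\Lambda$. The $A$-bimodule $M=B/A$ has homology in degrees $\le-1$.

*K-theory.* We use [BL, Theorem 1.1]. It says that if $R$ is a coconnective ring spectrum, $\pi_0R$ is regular coherent, and $\tau_{\le-1}R$ has Tor-amplitude $\le-1$ over $\pi_0R$, then $\pi_0R\to R$ is an equivalence on connective K-theory.

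This applies to $R=B\otimes S$ for $S$ smooth and commutative. Indeed, $\Lambda\otimes S$ is regular noetherian, and each $H_i(B)\otimes S$ is projective over it. By Bass's fundamental theorem, $K_{-n}(-\otimes S)$ is a natural retract of $K_0(-\otimes S[\mathbb Z^n])$, so the negative K-groups agree too. Now apply (K1).

*Cyclic homology.* Filter the cyclic object $B^{\otimes(\bullet+1)}$ by letting $\operatorname{Fil}_n$ be spanned by tensors with at most $n$ factors outside $A$. This is an exhaustive filtration by cyclic subobjects, with $\operatorname{Fil}_0=A^{\otimes(\bullet+1)}$. The quotient $\operatorname{gr}_n$ is the part with exactly $n$ factors in $M$ of the cyclic object of the square-zero extension $A\oplus M$. We use the same notation for the associated mixed complexes. Fix $n\ge1$.

First, $HP(\operatorname{gr}_n)=0$, by Goodwillie's grading argument. Consider the homomorphism
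$$A\oplus M\to(A\oplus M)[t],\qquad a+m\mapsto a+tm.$$
Its specializations at $t=0$ and $t=1$ agree on $HP$ by (K2). They act on the direct summand $\operatorname{gr}_n$ by $0$ and $1$.

Second, $\operatorname{gr}_n$ has homology in degrees $\le d$. Let $N$ be the $n$-fold derived tensor power of $M$ over $A$. Since $\Lambda$ is semisimple, $N$ has homology in degrees $\le-n$. By Lemma 3.2, $HH(A,N)$ has homology in degrees $\le d-n$. In $\operatorname{gr}_n$, the chains whose zeroth factor lies in $M$ form a subcomplex. The strings of elements of $A$ between consecutive factors in $M$ form bar complexes. Hence this subcomplex computes $HH(A,N)[n-1]$, and the quotient computes $HH(A,N)[n]$. This gives the bound.

Thus every $\operatorname{Fil}_n/\operatorname{Fil}_0$ has zero periodic homology and has homology in degrees $\le d$. By Lemma 3.1 the same holds for their colimit, which is the cofibre of $HH(A)\to HH(B)$. Lemma 3.2 completes the proof. ∎

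**Proof of Theorem A.** Let $\omega:\mathcal H\to\operatorname{mod}R$ be the given functor on the heart, and put $d=\dim R$. Let $\mathcal H_k$ be the Serre subcategory of objects $x$ with $\dim\operatorname{Supp}\omega(x)\le k$. Let $\mathcal C_k$ consist of the objects with homology in $\mathcal H_k$. Then $\mathcal C_{-1}=0$ and $\mathcal C_d=\mathcal C$. By Lemma 3.1 it suffices to show that each $\mathcal C_k/\mathcal C_{k-1}$ lies in $\mathcal L_d$.

This quotient has a bounded t-structure with heart $\mathcal H_k/\mathcal H_{k-1}$; see [AGH, Proposition 2.20] and [CR, §3]. The function
$$x\longmapsto\sum_{\dim R/\mathfrak p=k}\operatorname{length}\omega(x)_{\mathfrak p}$$
is finite and additive on $\mathcal H_k$, and vanishes exactly on $\mathcal H_{k-1}$. So every object of the quotient heart has finite length.

Let $s$ be a simple object of this heart. We claim that the division algebra $D=\operatorname{End}(s)$ is $d$-bounded. Choose $\mathfrak p$ as above with $\omega(s)_{\mathfrak p}\neq0$. The ring $R_{\mathfrak p}$ contains a field $\kappa=\mathbb C(x_1,\dots,x_k)$ over which its residue field is finite. The action on $\omega(s)_{\mathfrak p}$ therefore embeds $D$ in a matrix algebra over $\kappa$. So $D$ is PI, and by Kaplansky's theorem it is finite over its centre $Z$. The field $Z$ embeds in a residue field of the finite commutative $\kappa$-algebra it generates. It is therefore finitely generated, of transcendence degree $\le k$. This proves the claim.

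Finally, $\mathcal C_k/\mathcal C_{k-1}$ is the filtered union of the categories $\operatorname{Perf}(R\operatorname{End}(s_1\oplus\dots\oplus s_m))$, for finite sets of pairwise non-isomorphic simple objects. Each lies in $\mathcal L_d$ by Proposition 3.3, and so does the union by Lemma 3.1.

For the statement about stacks, the heart consists of coherent $H_0\mathcal A$-modules. Let $\omega$ forget the module structure and pull back to a smooth affine atlas of the classical truncation. ∎

## 4. Affine bundles and reduction to a torus

The reduction from $GL_n$ to its maximal torus passes through an affine bundle. Homotopy K-theory is known to be invariant under affine bundles on smooth stacks, and on stacks where such bundles split Nisnevich locally; see [HK] and [EKS]. For general quotient stacks, Hoyois [Ho] builds this invariance into his definition. We show that over $\mathbb C$ it is automatic for the bundles we need. The argument follows the pattern of Atiyah's index-theoretic proof of Bott periodicity.

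Let $H$ be a linear algebraic group, and let $\mathcal C$ be a dg category that is a module over $\operatorname{Perf}BH$. For an $H$-variety $Y$, put
$$\mathcal C\langle Y\rangle=\mathcal C\otimes_{\operatorname{Perf}BH}\operatorname{Perf}[Y/H].$$
Since $\operatorname{Perf}BH$ is rigid, tensor products over it preserve exact sequences.

**Theorem 4.1.** *Let $H$ act on $V=\mathbb A^1$ by affine transformations. Let $E$ be an $\mathbb A^1$-invariant localizing invariant of $\operatorname{Perf}BH$-modules. Then $E(\mathcal C)\to E(\mathcal C\langle V\rangle)$ is an equivalence for every $\mathcal C$.*

*Proof.* **Step 1: the map has a left inverse.** Let $P=V\cup\{\infty\}$ be the projective line. Let $\mathcal T$ be the abelian category of equivariant coherent sheaves on $P$ supported at $\infty$. By the Artin–Rees lemma, $D^b(\mathcal T)$ is the kernel of the localization $\operatorname{Perf}[P/H]\to\operatorname{Perf}[V/H]$. Put $\mathcal C_\infty=\mathcal C\otimes_{\operatorname{Perf}BH}D^b(\mathcal T)$. We obtain a cofibre sequence
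$$E(\mathcal C_\infty)\to E(\mathcal C\langle P\rangle)\to E(\mathcal C\langle V\rangle).\tag{2}$$

Let $L$ be $\mathcal O(-\infty)$, twisted by a character so that $H$ acts trivially on its fibre at $\infty$. The functors $R\Gamma$ and $R\Gamma(-\otimes L)$ are $\operatorname{Perf}BH$-linear, so they define
$$r=E(R\Gamma)-E(R\Gamma(-\otimes L)):\ E(\mathcal C\langle P\rangle)\to E(\mathcal C).$$
Since $R\Gamma(\mathcal O)=\mathbb C$ and $R\Gamma(L)=0$, the map $r$ is left inverse to pullback. By (2), it suffices to show that $r$ is null on $E(\mathcal C_\infty)$.

Choose a parameter $z$ and a generator $\ell$ of $L$ at $\infty$. Then $h\ell=c(h)\ell$, where
$$c\in1+z\,\mathcal O(H)[[z]],\qquad c(hh')=c(h)\cdot h(c(h')).$$
Because the characteristic is zero, we can form
$$c^t=\exp(t\log c)\in1+z\,\mathcal O(H)[t][[z]].$$
It satisfies the same cocycle identity.

An object $M\in\mathcal T$ is a finite-dimensional vector space on which $z$ is nilpotent. Hence $h*m=c(h)^t\,h(m)$ defines an algebraic $\mathbb C[t]$-linear representation of $H$ on $M[t]$. This construction is exact in $M$ and commutes with tensoring by representations of $H$. It therefore induces a $\operatorname{Perf}BH$-linear functor
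$$D^b(\mathcal T)\to(\operatorname{Perf}BH)[t],$$
and thus a functor $\mathcal C_\infty\to\mathcal C[t]$. Its specializations at $t=0$ and $t=1$ are $R\Gamma$ and $R\Gamma(-\otimes L)$. By $\mathbb A^1$-invariance they induce homotopic maps on $E$, as required.

**Step 2: the cofibre vanishes.** The functor
$$E'(\mathcal C)=\operatorname{cofib}\big(E(\mathcal C)\to E(\mathcal C\langle V\rangle)\big)$$
is again an $\mathbb A^1$-invariant localizing invariant. By Step 1, $E'(\mathcal C)$ is a retract of
$$E'(\mathcal C\langle V\rangle)=\operatorname{cofib}\big(E(\mathcal C\langle V\rangle)\to E(\mathcal C\langle V\times V\rangle)\big).$$
The projection $V\times V\to V$ is an equivariant $\mathbb A^1$-homotopy equivalence. Its inverse is the diagonal, and the homotopy is $(x,y,t)\mapsto(x,(1-t)x+ty)$. So this cofibre is zero. ∎

**Corollary 4.2.** *Let $T\subset GL_n$ be the diagonal torus, and let $E$ be an $\mathbb A^1$-invariant localizing invariant of dg categories. For every $\operatorname{Perf}BGL_n$-module $\mathcal C$, the spectrum $E(\mathcal C)$ is a retract of $E(\mathcal C\otimes_{\operatorname{Perf}BGL_n}\operatorname{Perf}BT)$, naturally in $\mathcal C$.*

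*Proof.* Adjoin the positive root subgroups to $T$ in order of decreasing height. This gives subgroups $T=H_0\subset\dots\subset H_N$ with $H_N$ a Borel subgroup. Each $H_i/H_{i-1}$ is a line on which $H_i$ acts by affine transformations.

Put $\mathcal C_i=\mathcal C\otimes_{\operatorname{Perf}BGL_n}\operatorname{Perf}BH_i$. Theorem 4.1 for $H_i$ gives $E(\mathcal C_i)\simeq E(\mathcal C_{i-1})$. Since $R\Gamma(GL_n/H_N,\mathcal O)=\mathbb C$, pushforward is left inverse to the pullback $\mathcal C\to\mathcal C_N$. ∎

## 5. Graded PI algebras

Here "graded" means $\mathbb Z^r$-graded, or equivalently equipped with an action of $T=\mathbb G_m^r$. For a graded dg algebra $A$, let $F^{\rm gr}(A)$ be the value of $F$ on the category $\operatorname{Perf}^{\rm gr}A$ of perfect graded modules.

Properties (K3) and (K4) hold for $F^{\rm gr}$, with graded maps and homogeneous ideals. To see this, form the algebra of finite matrices $A^\#=\bigoplus_{\lambda,\mu}A_{\lambda-\mu}$ and its unitalization $A^{\#+}$. The diagonal idempotents generate a copy of $\operatorname{Perf}^{\rm gr}A$, and we get an exact sequence
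$$\operatorname{Perf}^{\rm gr}A\to\operatorname{Perf}A^{\#+}\to\operatorname{Perf}\mathbb C.$$
So $F^{\rm gr}(A)=F(A^{\#+})$. The construction $A\mapsto A^{\#+}$ preserves the hypotheses of (K3) and (K4).

We use the following classical facts about a finitely generated PI algebra $A$; see [MR, §§13.6, 13.9, 13.10], [Ro, §6.3] and [Br].

**(P1)** The classical Krull dimension $\dim A$ is finite. There are finitely many minimal primes, and their intersection is nilpotent (Razmyslov–Kemer–Braun).

**(P2)** If $A$ is prime, its ring of fractions $Q$ is central simple. The *trace ring* $A'\subset Q$, generated by $A$ and the reduced traces of its elements, is a finite module over its centre. That centre is a finitely generated domain of dimension $\dim A$. The rings $A$ and $A'$ share a nonzero ideal.

**Proposition 5.1.** *$F^{\rm gr}(A)=0$ for every finitely generated graded PI algebra $A$.*

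*Proof.* For commutative $A$ this is [Kh, Theorem A(ii)], applied to $[\operatorname{Spec}A/T]$. In general we induct on $d=\dim A$, starting from the zero algebra.

**Step 1: reduction to prime $A$.** The divisible group $T(\mathbb C)$ acts trivially on the finite set of minimal primes $P_1,\dots,P_m$, so these are homogeneous. By (P1) and (K3) we may assume that their intersection is zero. If $m>1$, the ideal $J=P_2\cap\dots\cap P_m$ maps isomorphically onto an ideal of $A/P_1$, and $\dim A/(P_1+J)<d$. By (K4) and induction on $m$, it suffices to treat prime $A$.

**Step 2: reduction to $A$ finite over its centre.** The reduced trace commutes with the action of $T(\mathbb C)$ on $Q$, so the trace ring $A'$ is graded. The largest common ideal $J$ of $A$ and $A'$ is nonzero and homogeneous. Both $A/J$ and $A'/J$ have dimension $<d$. Hence $F^{\rm gr}(A)\simeq F^{\rm gr}(A')$ by (K4).

We may therefore assume that $A$ is prime and finite over its centre $R$, a finitely generated graded domain of dimension $d$.

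**Step 3: $F^{\rm gr}$ depends only on the generic fibre.** Let $\mathbb K$ be obtained from $R$ by inverting all nonzero homogeneous elements. By a *$\mathbb K$-algebra* we mean a graded algebra over $\mathbb K$ that is finite as a module. An *order* in a $\mathbb K$-algebra is a graded $R$-subalgebra that is finite over $R$ and spans it over $\mathbb K$. Orders exist, by clearing denominators in the multiplication table of a homogeneous basis. The intersection of two orders is an order.

If $A_1\subset A_2$ are orders, then $gA_2\subset A_1$ for some nonzero homogeneous $g\in R$. The quotients by the common ideal $gA_2$ are finite over $R/g$, so they have dimension $<d$. By (K4), the map $F^{\rm gr}(A_1)\to F^{\rm gr}(A_2)$ is an equivalence.

Consequently
$$\Phi(B)=\pi_*F^{\rm gr}(\text{any order in }B)$$
is a well-defined functor on $\mathbb K$-algebras. To evaluate it on $\varphi:B_1\to B_2$, choose orders $A_i\subset B_i$ and use the map $A_1\cap\varphi^{-1}(A_2)\to A_2$. This functor has two properties:

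- $\Phi(B)=0$ if $B$ is commutative.
- $\Phi(\operatorname{End}_BW)\cong\Phi(B)$ if $W$ is a nonzero graded free $B$-module of finite rank. Indeed, a free lattice in $W$ over an order of $B$ gives a graded Morita equivalence of orders.

The algebra $A\otimes_R\mathbb K$ is prime and finite over $\mathbb K$. By the graded Wedderburn theorem [NV, §2.10], it has the form $\operatorname{End}_\Delta W$, where $\Delta$ is a graded division $\mathbb K$-algebra. It remains to show that $\Phi(\Delta)=0$.

**Step 4: a transfer.** Let $\Gamma\subset\Gamma'$ be the groups of degrees occurring in $\mathbb K$ and in $\Delta$. The quotient $\Gamma'/\Gamma$ is finite. Let $Z$ be the centre of the division algebra $\Delta_0$, put $e=[\Delta_0:Z]$, and set
$$\mathbb L=Z\otimes_{\mathbb K_0}\mathbb K\ \subset\ \Delta'=\Delta_0\otimes_{\mathbb K_0}\mathbb K=\bigoplus_{\lambda\in\Gamma}\Delta_\lambda .$$
Then $\mathbb L$ is a commutative graded division algebra, so $\Delta$ is a graded free right $\mathbb L$-module.

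By (1), $\Delta'\otimes_{\mathbb L}\Delta'\cong(\Delta')^{\oplus e}$ as graded bimodules. Hence
$$\Delta\otimes_{\mathbb L}\Delta\cong(\Delta\otimes_{\Delta'}\Delta)^{\oplus e}.$$
Next consider the map
$$\Delta\otimes_{\Delta'}\Delta\longrightarrow\bigoplus_{\chi:\,\Gamma'/\Gamma\to\mathbb C^\times}\Delta,\qquad a\otimes b\longmapsto\big(\chi(\deg a)\,ab\big)_\chi .$$
Choose a homogeneous unit $u_\gamma$ with degree in each coset $\gamma\in\Gamma'/\Gamma$. The elements $u_\gamma\otimes u_\gamma^{-1}$ form a right $\Delta$-basis of the source. In this basis the matrix of the map is the character table of $\Gamma'/\Gamma$, so the map is bijective.

Put $k=e\,|\Gamma'/\Gamma|$. Left multiplication and extension of scalars give homomorphisms of $\mathbb K$-algebras
$$\Delta\to\operatorname{End}_{\mathbb L}(\Delta)\to\operatorname{End}_\Delta(\Delta\otimes_{\mathbb L}\Delta)\cong M_k(\Delta).$$
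By the preceding computation, the composite has the form
$$a\mapsto\operatorname{diag}\big(\chi_1(\deg a)a,\dots,\chi_k(\deg a)a\big).$$

Extend each $\chi_j$ to a character of $\mathbb Z^r$. The automorphism $a\mapsto\chi_j(\deg a)a$ preserves every order. On graded modules it induces a functor isomorphic to the identity, through multiplication by $\chi_j(\lambda)$ in degree $\lambda$. So the composite induces multiplication by $k$ on $\Phi(\Delta)$. But it factors through $\Phi(\operatorname{End}_{\mathbb L}\Delta)\cong\Phi(\mathbb L)=0$. Since $\Phi(\Delta)$ is rational, it vanishes. ∎

## 6. Proofs of Theorems B and C

**Proof of Theorem B.** Embed $G$ in $GL_n$. Replacing $X$ by $X\times^GGL_n$, we may assume that $G=GL_n$.

The map $BT\to BGL_n$ is affine, so base change along it amounts to taking modules over $\mathcal O(GL_n/T)$. As $D_{\rm qc}(\mathcal X)$ is compactly generated, this gives
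$$\operatorname{Perf}(\mathcal X,\mathcal A)\otimes_{\operatorname{Perf}BGL_n}\operatorname{Perf}BT\simeq\operatorname{Perf}([X/T],\mathcal A).\tag{3}$$
By (K2) and Corollary 4.2, it suffices to show that $F$ vanishes on the right side.

We use two facts about torus actions, recalled with references in [Kh, §1]. First, quasi-coherent complexes on $[X/T]$ with any prescribed closed support are compactly generated. The same then holds for $\mathcal A$-modules. Hence $F(\operatorname{Perf}([-/T],\mathcal A))$ satisfies Mayer–Vietoris for equivariant Nisnevich squares. Second, by the generalized Sumihiro theorem, $X$ is built by finitely many such squares from quasi-affine $T$-schemes étale over $X$. Each of these has a finite cover by invariant affine open subsets.

We may therefore assume that $X$ is affine. The category is then $\operatorname{Perf}^{\rm gr}A$, where $A=\Gamma(X,\mathcal A)$ is connective and $H_0A$ is a finitely generated graded PI algebra. By (K3) and Proposition 5.1,
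$$F^{\rm gr}(A)\simeq F^{\rm gr}(H_0A)=0.\qquad∎$$

**Proof of Theorem C.** On the category of $G$-quasi-projective schemes, consider the presheaves of spectra
$$E_1(X)=K^{\rm top}(\operatorname{Perf}[X/G]),\qquad E_2(X)=KU_{G_c}(X(\mathbb C)).$$
On smooth schemes, passing from algebraic to topological vector bundles defines a map of presheaves $\rho:E_1\to E_2$. It is an equivalence by [HLP]. We show that both presheaves are right Kan extended from smooth schemes, so that $\rho$ extends to the required equivalence.

An *abstract blow-up square* is the cartesian square formed by an equivariant closed immersion $Z\to X$ and an equivariant proper map $X'\to X$ that is invertible over $X\setminus Z$.

*The presheaf $E_1$ sends these squares to cartesian squares.* Embed $G$ in $GL_n$. By (3) and Corollary 4.2, $E_1(X)$ is a natural retract of
$$K^{\rm top}\big(\operatorname{Perf}[(X\times^GGL_n)/T]\big).$$
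For torus quotients, every localizing invariant satisfying (K3) sends abstract blow-up squares to cartesian squares [Kh, Corollary 1.3], [ES]. A retract of a cartesian square is cartesian.

*So does $E_2$.* The fixed points of a closed subgroup of $G_c$ are those of its Zariski closure. So on fixed points we again have the complex points of an abstract blow-up square. This is a homotopy pushout, by properness and the triangulability of algebraic pairs. The original square is therefore a homotopy pushout of $G_c$-spaces.

Both presheaves vanish on the empty scheme. By [AHW, Theorem 3.2.5], they are sheaves for the topology generated by abstract blow-up squares.

*Every sheaf of spectra for this topology is a hypersheaf.* We must show that a sheaf $E$ with zero homotopy sheaves vanishes on every $X$. We induct on $\dim X$. Let $X_i$ be the reduced $G$-irreducible components of $X$. Every covering sieve contains equivariant proper birational maps $X_i'\to X_i$. This holds for the generating covers by taking strict transforms, and it persists under composition.

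A class in $\pi_nE(X)$ vanishes on a covering sieve, hence on some such $\coprod X_i'$. The map $\coprod X'_i\to X_{\rm red}$ is an isomorphism outside closed subschemes of smaller dimension. By blow-up descent and induction, $E(X)\simeq E(X_{\rm red})\simeq E(\coprod X_i')$. So the class is zero.

By equivariant resolution of singularities, every object is covered by smooth objects. Hypersheaves are right Kan extended from any full subcategory with this property [Ao, Theorem A.6]. ∎

## 7. Proof of Proposition D

**If an algebra $A$ has countable dimension, then $K^{\rm top}_*(A)$ is countable.** The realization of connective K-theory is the group completion of the realization of the stack of finitely generated projective modules [Bl, §4.7]. Present this stack by the groupoid of idempotent matrices over $A\otimes S$. Each level of its nerve is a countable increasing union of affine schemes of finite type. So its realization is a countable CW complex up to homotopy, and the group completion has countable homotopy groups.

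The Bass construction [TT, §6] builds nonconnective K-theory by shifts and countable colimits from the connective K-theory of the algebras $A[\mathbb N^a\times\mathbb Z^b]$. Realization commutes with these operations. Inverting the Bott element is another countable colimit. This proves the claim.

**A finitely presented example.** Let $\Theta$ be Thompson's group of dyadic piecewise linear homeomorphisms of the interval. It is finitely presented, and $H_n(\Theta;\mathbb Z)\cong\mathbb Z^2$ for all $n\ge1$ [BG]. The conjugacy class of the identity contributes the direct summand
$$\prod_{n\ge0}H_{2n}(\Theta;\mathbb C)$$
to $HP_0(\mathbb C[\Theta])$ [Bu]. This has uncountable dimension, so $F(\mathbb C[\Theta])\ne0$.

**A smooth example and a proper example.** By [NRS], every finitely presented algebra is Morita equivalent to a universal localization $\sigma^{-1}\Lambda$. Here $\Lambda$ is a finite-dimensional algebra of finite global dimension, and $\sigma$ is a finite set of maps between finitely generated projective modules. Apply this to $\mathbb C[\Theta]$.

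Let $B$ be the derived endomorphism algebra of the sum of the cones of the maps in $\sigma$. It is proper. There is an exact sequence
$$\operatorname{Perf}B\to\operatorname{Perf}\Lambda\to\operatorname{Perf}\widetilde\Lambda,$$
where $\widetilde\Lambda$ is connective and $H_0\widetilde\Lambda=\sigma^{-1}\Lambda$ [NR]. As a localization of a smooth algebra, $\widetilde\Lambda$ is smooth [Ke, Proposition 3.10].

By (K3), $F(\widetilde\Lambda)\simeq F(\mathbb C[\Theta])\ne0$. Since $F(\Lambda)=0$ by Theorem B, we also have $F(B)\neq0$. ∎

## References

- [AGH] B. Antieau, D. Gepner, J. Heller, *K-theoretic obstructions to bounded t-structures*, Invent. Math. 216 (2019).
- [AHW] A. Asok, M. Hoyois, M. Wendt, *Affine representability results in $\mathbb A^1$-homotopy theory I*, Duke Math. J. 166 (2017).
- [Ao] K. Aoki, *Tensor triangular geometry of filtered objects and sheaves*, Math. Z. 303 (2023).
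- [BFN] D. Ben-Zvi, J. Francis, D. Nadler, *Integral transforms and Drinfeld centers in derived algebraic geometry*, J. Amer. Math. Soc. 23 (2010).
- [BG] K. Brown, R. Geoghegan, *An infinite-dimensional torsion-free $FP_\infty$ group*, Invent. Math. 77 (1984).
- [Bl] A. Blanc, *Topological K-theory of complex noncommutative spaces*, Compos. Math. 152 (2016).
- [BL] R. Burklund, I. Levy, *On the K-theory of regular coconnective rings*, arXiv:2112.14723.
- [BP] J. Brodzki, R. Plymen, *Periodic cyclic homology of certain nuclear algebras*, arXiv:math/9906003.
- [Br] A. Braun, *The nilpotency of the radical in a finitely generated PI ring*, J. Algebra 89 (1984).
- [Bu] D. Burghelea, *The cyclic homology of the group rings*, Comment. Math. Helv. 60 (1985).
- [BW] M. Brown, M. Walker, *Dévissage for periodic cyclic homology of complete intersections*, arXiv:2307.14261.
- [CQ] J. Cuntz, D. Quillen, *Excision in bivariant periodic cyclic cohomology*, Invent. Math. 127 (1997).
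- [CR] J. Chuang, R. Rouquier, *Perverse equivalences*, preprint.
- [EKS] E. Elmanto, D. Kubrak, V. Sosnilo, *On filtered algebraic K-theory of stacks I*, arXiv:2503.09928.
- [ES] E. Elmanto, V. Sosnilo, *On nilpotent extensions of $\infty$-categories and the cyclotomic trace*, arXiv:2010.09155.
- [Go] T. Goodwillie, *Cyclic homology, derivations, and the free loopspace*, Topology 24 (1985).
- [HK] M. Hoyois, A. Krishna, *Vanishing theorems for the negative K-theory of stacks*, arXiv:1705.02295.
- [HLP] D. Halpern-Leistner, D. Pomerleano, *Equivariant Hodge theory and noncommutative geometry*, Geom. Topol. 24 (2020).
- [Ho] M. Hoyois, *Cdh descent in equivariant homotopy K-theory*, arXiv:1604.06410.
- [Ke] B. Keller, *Deformed Calabi–Yau completions*, J. Reine Angew. Math. 654 (2011).
- [Kh] A. Khan, *The lattice property for perfect complexes on singular stacks*, arXiv:2308.01617.
- [Ko] A. Konovalov, *Nilpotent invariance of semi-topological K-theory of dg-algebras and the lattice conjecture*, arXiv:2102.01566.
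- [KS] A. Kundu, B. Sreedhar, *A Hochschild–Kostant–Rosenberg type theorem for coherent matrix factorizations*, arXiv:2609.30018.
- [MR] J. McConnell, J. Robson, *Noncommutative Noetherian Rings*, AMS, 2001.
- [NR] A. Neeman, A. Ranicki, *Noncommutative localisation in algebraic K-theory I*, Geom. Topol. 8 (2004).
- [NRS] A. Neeman, A. Ranicki, A. Schofield, *Representations of algebras as universal localizations*, Math. Proc. Cambridge Philos. Soc. 136 (2004).
- [NV] C. Năstăsescu, F. Van Oystaeyen, *Methods of Graded Rings*, Lecture Notes in Math. 1836.
- [Ro] L. Rowen, *Ring Theory*, vol. II, Academic Press, 1988.
- [To] P. Tomasini, *Adelic descent for equivariant elliptic cohomology*, arXiv:2310.09598.
- [TT] R. Thomason, T. Trobaugh, *Higher algebraic K-theory of schemes and of derived categories*, The Grothendieck Festschrift III, 1990.
- [TV] G. Tabuada, M. Van den Bergh, *Noncommutative motives of Azumaya algebras*, J. Inst. Math. Jussieu 14 (2015).
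- [We] C. Weibel, *Homotopy algebraic K-theory*, Contemp. Math. 83 (1989).
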